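# Crossed ribbon categories from quantum groups at roots of unity, and invariants of 3-manifolds with flat $G(\mathbb C)$-connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected complex semisimple group. We prove that every modular category with a rational $G$-action, semisimple or not, extends to a $G$-crossed ribbon category with a modified trace. This applies to small quantum groups of all types, at both odd and even roots of unity. At odd order, the components of the extension are the module categories of the unrestricted quantum group, and the trace is that of Geer and Patureau-Mirand. We obtain invariants of links and closed 3-manifolds with flat $G$-connections, with no phase ambiguity.

## 1. Introduction

### Previous results

Geer and Patureau-Mirand [GP2] constructed a trace on the projective modules of the unrestricted quantum group $U_\xi(\mathfrak g)$, for use in topology. The goal, going back to Kashaev and Reshetikhin [KR] and restated in [BGPR], is to construct quantum invariants of links and 3-manifolds with flat connections for a complex simple Lie group $G$. The best results I know are the following.

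- [KR] constructs a holonomy braiding for generic modules, determined up to scalars.
- For $\mathfrak{sl}_2$, [BGPR] obtains link invariants up to a root of unity. McPhail-Snyder [McS] constructs $\mathfrak{sl}_2$ tangle invariants without this ambiguity.
- Baseilhac and Benedetti [BB] construct invariants of links in 3-manifolds with flat $PSL_2(\mathbb C)$-bundles, up to roots of unity.
- For general $\mathfrak g$ there are 3-manifold invariants for abelian connections [CGP, DGP]. There are also Turaev–Viro invariants for the solvable Poisson dual group $G^*$ [GP1, CGHP].
- Kinnear [Ki] constructs a related invertible four-dimensional theory.

The missing structure is a $G$-crossed ribbon category, in Turaev's sense [Tu], extending the representations of the small quantum group. Such an extension is predicted by field theory and vertex algebras [CDGG, FL]. Negron [N2] expects it to be a variant of the De Concini–Kac category, and notes that its crossed tensor structure has not been constructed. We construct such an extension over the group of complex points.

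### Definitions

We work over $\mathbb C$. Tensor categories are abelian and rigid, and coherence isomorphisms are suppressed. A finite braided tensor category $\mathcal B$ is *nondegenerate* if its Müger centre is trivial. Equivalently, $Z(\mathcal B)\simeq\mathcal B\boxtimes\mathcal B^{\rm rev}$ [Sh]. It is *modular* if it is also ribbon.

Let an algebraic group $G$ act on $\mathcal B$ by braided autoequivalences $\varphi_g$. Call the action *rational* if there is an equivariant object $P$, containing a projective generator as a summand, such that $G$ acts algebraically on $\operatorname{Hom}(P,P)$ and $\operatorname{Hom}(P,P\otimes P)$.

For example, let $\mathcal B$ be a finite de-equivariantization of a braided tensor category $\mathcal A$ along a central copy of $\operatorname{Rep}G$. The free modules $\mathcal O(G)\otimes V$, for $V\in\mathcal A$, are equivariant. Their Hom spaces are algebraic representations, and every object is a quotient of one of them. So the action is rational.

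A *$G$-crossed braided extension* of $\mathcal B$ consists of:

- a tensor category $\mathcal C=\bigoplus_{g\in G(\mathbb C)}\mathcal C_g$, with each $\mathcal C_g$ finite and nonzero and $\mathcal C_1=\mathcal B$;
- an action $\varphi$ by tensor autoequivalences with $\varphi_k\mathcal C_g=\mathcal C_{kgk^{-1}}$;
- natural isomorphisms $c_{X,Y}:X\otimes Y\to\varphi_g(Y)\otimes X$ for $X\in\mathcal C_g$, compatible with $\varphi$ and satisfying the hexagon axioms.

These must restrict to the given action and braiding on $\mathcal B$. The extension is *ribbon* if it has a $\varphi$-invariant pivotal structure for which the left and right positive curls $X\to\varphi_gX$ agree.

### New results

**Theorem A.** Let a connected complex semisimple group $G$ act rationally on a nondegenerate finite braided tensor category $\mathcal B$.

1. If $H^5(BG;\mathbb Z)=0$, then $\mathcal B$ has a $G$-crossed braided extension $\mathcal C$ whose structure constants are Borel functions of the group elements. The hypothesis holds if $G$ is simply connected, or adjoint of type $A_n$, $C_{2n+1}$, $D_{2n+1}$, $E_6$ or $E_7$.
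2. If $G$ is simply connected and $\mathcal B$ is modular, the ribbon structure extends uniquely to $\mathcal C$. The projective objects of $\mathcal C$ carry a nondegenerate, $G$-invariant, two-sided modified trace $\mathsf t$, unique up to a scalar.
3. If $G$ is simple and simply connected, any two extensions as in (1) differ by a class in the Borel cohomology group $H^3_b(G,\mathbb C^\times)\cong\mathbb Z\oplus\mathbb C$.

The parameters in (3) match the integer and complex levels of complex Chern–Simons theory [Wi].

Theorem A covers even roots of unity as follows. Let $H$ be simple and simply connected, and let the order of $q$ be divisible by twice the lacing number. Negron [N1] proves that the de-equivariantization of $\operatorname{Rep}H_q$ along $\operatorname{Rep}H^\vee$ is modular, where $H^\vee$ is the Langlands dual group. In every type, this small quantum group category therefore has a crossed ribbon extension by the universal cover of $H^\vee$. It has a crossed braided extension by $H^\vee$ itself, except possibly when $H^\vee$ has type $B_n$, $C_{2n}$ or $D_{2n}$.

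At odd order we identify the extension. Let $G$ be simple and simply connected with Lie algebra $\mathfrak g$. Let $\xi$ have odd order $\ell>1$, prime to the determinant of the Cartan matrix, and prime to $3$ in type $G_2$. Let $\mathcal D=\bigoplus_{\chi\in G^*}\mathcal D_\chi$ be the category of weight modules of $U_\xi(\mathfrak g)$ from [GP2], for the weight lattice. Apply Theorem A to $\mathcal B=\mathcal D_1$.

**Theorem B.** There are homomorphisms $\chi\mapsto\chi_\pm$ from $G^*$ to opposite Borel subgroups $B^\pm$ such that $\pi(\chi)=\chi_-\chi_+^{-1}$ maps $G^*$ onto the big cell $B^-B^+$. Put
$$\mathcal E=\bigoplus_{\chi\in G^*}\mathcal E_\chi,\qquad \mathcal E_\chi=\mathcal C_{\pi(\chi)},\qquad X\odot Y=X\otimes\varphi_{\chi_+}Y\quad(X\in\mathcal E_\chi).$$
After the associator of $\mathcal D$ is multiplied by a scalar 3-cocycle on $G^*$, there is a graded pivotal tensor equivalence $\mathcal D\simeq\mathcal E$. It carries the trace of [GP2] to a multiple of $\mathsf t$. Every $\mathcal C_g$ is equivalent to some $\mathcal D_\chi$, and $\mathcal C_g$ is semisimple when $g$ is regular semisimple.

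**Theorem C.** Fix $\mathcal C$ as in Theorem A(2). Let $M$ be a closed connected oriented 3-manifold, $\Gamma\subset M$ a possibly empty $\mathcal C$-coloured ribbon graph, and $\rho$ a flat $G$-bundle on $M\setminus\Gamma$. Assume that $\Gamma$ has a projective edge, or that $\mathcal C_g$ is semisimple for some holonomy $g$ of $\rho$. Then the surgery formula (6.3) defines a diffeomorphism invariant
$$Z(M,\Gamma,\rho)\in\mathbb C .$$
For trivial $\rho$ it is the renormalized Lyubashenko invariant of [DGGPR].

For links with a projective colour, $\rho$ is arbitrary. In the setting of Theorem B, no graph is needed as soon as one holonomy is regular semisimple. This includes every Zariski-dense representation of $\pi_1M$.

**Scope.** The extension depends measurably on $g$, and I do not claim that it can be made algebraic. One scalar cochain is obtained from a vanishing theorem rather than a formula. I do not identify the components at even order, or compare normalizations with [BB, BGPR, McS].

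**Method.** Extension theory [ENO2, DN2] reduces existence to an obstruction in $H^4(G^\delta,\mathbb C^\times)$, where $G^\delta$ is $G$ made discrete. This group is not known. We show that the obstruction has a Borel representative, and Borel cohomology can be computed. For compact groups and semisimple categories, related ideas appear in physics [CHJ].

## 2. Three lemmas

Write $H_b^*$ for Moore's group cohomology with Borel cochains [Mo].

**Lemma 2.1.** For $G$ connected and semisimple, $H^4_b(G,\mathbb C^\times)$ embeds in $H^5(BG;\mathbb Z)$. The latter vanishes for the groups listed in Theorem A(1). For $G$ simple and simply connected, $H^3_b(G,\mathbb C^\times)\cong\mathbb Z\oplus\mathbb C$.

*Proof.* The exponential sequence gives a long exact sequence in $H_b^*$. By [AM, Theorems A and E], $H_b^n(G,\mathbb Z)=H^n(BG;\mathbb Z)$, and $H_b^n(G,\mathbb C)$ is continuous cohomology. By van Est's theorem, the latter is $H^n(K;\mathbb C)$ for a maximal compact subgroup $K$. So we have an exact sequence
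$$H^n(BG;\mathbb Z)\to H^n(K;\mathbb C)\to H^n_b(G,\mathbb C^\times)\to H^{n+1}(BG;\mathbb Z)\to H^{n+1}(K;\mathbb C).$$
The ring $H^*(K;\mathbb C)$ is exterior on generators of odd degree at least $3$. Hence $H^4(K;\mathbb C)=0$, which gives the embedding.

If $G$ is simply connected, $BG$ is 3-connected and $H_4(BG)=\pi_3G$ is free. The odd rational cohomology of $BG$ vanishes, so $H^5(BG;\mathbb Z)=0$. If $G$ is also simple, then $H^3(K;\mathbb C)=\mathbb C$ and $H^4(BG;\mathbb Z)=\mathbb Z$, which gives $H_b^3$.

Now let $G$ be one of the listed adjoint groups, with $\pi_1G=\mathbb Z/m$. The Serre spectral sequence of $B\widetilde G\to BG\to K(\mathbb Z/m,2)$ gives an exact sequence
$$H^4(BG)\to H^4(B\widetilde G)=\mathbb Z\to H^5(K(\mathbb Z/m,2))\to H^5(BG)\to0 .$$
The third group has order $m$ for $m$ odd and $2m$ for $m$ even.

On the maximal torus, the generator of $H^4(B\widetilde G)$ is the invariant quadratic form equal to $1$ on short coroots. A multiple that comes from $BG$ must be integral on all coweights. On a suitable minuscule coweight the form takes these values:

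| Type | $A_{n-1}$ | $C_n$, $n$ odd | $D_n$, $n$ odd | $E_6$ | $E_7$ |
|---|---|---|---|---|---|
| Value | $(n-1)/2n$ | $n/4$ | $n/8$ | $2/3$ | $3/4$ |

In each case the reduced denominator equals the order of the third group. So the map to that group is onto, and $H^5(BG)=0$. ∎

**Lemma 2.2.** If $G$ is simply connected and semisimple, then $G^\delta$ has no nontrivial characters or finite quotients, and $H^2(G^\delta,\mathbb C^\times)$ is torsion-free.

*Proof.* The group is perfect and is generated by its root subgroups, which are divisible. By the theorems of Steinberg and Matsumoto (see [SW]), $H_2(G^\delta;\mathbb Z)$ is a sum of copies of $K_2(\mathbb C)$. This group is divisible, being generated by bimultiplicative symbols. Hence $\operatorname{Hom}(H_2,\mathbb C^\times)$ is torsion-free. ∎

Call a subset of $\bigsqcup_n\mathbb R^n$ *tame* if it is a countable union of semialgebraic sets. Call a map tame if its graph is tame. Tame maps are Borel and are closed under composition. Their images and equalizers are tame.

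**Lemma 2.3.** A tame surjection has a tame section.

*Proof.* Write its graph as a union of semialgebraic sets $S_i$, with images $T_i$ in the target. By semialgebraic choice, $S_i\to T_i$ has a semialgebraic section. Use it over $T_i\setminus\bigcup_{j<i}T_j$. ∎

## 3. The crossed braided extension

### 3.1. Extension theory

We use results of [ENO2], extended to non-semisimple categories in [DN1] and [DN2, §8]. These papers grade by finite groups. In the statements below, that assumption serves only to make the total category finite: each construction and axiom involves finitely many components.

Write $\operatorname{Fun}_{\mathcal B}$ for right exact module functors and $\operatorname{Inv}$ for the finite group of invertible objects.

**(E1)** In a graded extension $\bigoplus\mathcal C_g$ of $\mathcal B$, each $\mathcal C_g$ is an invertible, hence exact, bimodule category, and $\mathcal C_g\boxtimes_{\mathcal B}\mathcal C_h\simeq\mathcal C_{gh}$. These properties imply that
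$$\mathcal C_h\to\operatorname{Fun}_{\mathcal B}(\mathcal C_g,\mathcal C_{gh}),\qquad Y\mapsto-\otimes Y\tag{3.1}$$
is an equivalence, and likewise on the other side. Also $J\mapsto J\otimes-$ identifies $Z(\mathcal B)$ with the bimodule endofunctors of $\mathcal C_g$.

**(E2)** If $\operatorname{Inv}Z(\mathcal B)=1$, two graded extensions whose components are equivalent as bimodule categories differ by a 3-cocycle twist of the associator.

Algebras in $\mathcal B$, bimodules and bimodule maps form a monoidal bicategory. Sending $A$ to its category $\mathcal B_A$ of right modules identifies it with the bicategory of finite module categories. Let $\operatorname{Pic}(\mathcal B)$ be the categorical group of Morita-invertible algebras and isomorphism classes of invertible bimodules.

For $V\in\mathcal B$, the functor $V\otimes-$ is a module endofunctor of $\mathcal B_A$ in two ways. We write $\alpha^+(V)$ when $c_{V,-}$ is used and $\alpha^-(V)$ when $c_{-,V}^{-1}$ is used. For invertible $A$, both $\alpha^\pm$ are tensor equivalences onto $\operatorname{Fun}_{\mathcal B}(\mathcal B_A,\mathcal B_A)$. They define a braided autoequivalence $\partial A$ by $\alpha^+\cong\alpha^-\circ\partial A$.

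**(E3)** For nondegenerate $\mathcal B$, the monoidal functor $\partial:\operatorname{Pic}(\mathcal B)\to\operatorname{Aut}^{\rm br}(\mathcal B)$ is an equivalence.

On isomorphism classes, (E3) is [DN1, §4]. On automorphisms of the unit, it says that double braiding gives a bijection $\operatorname{Inv}\mathcal B\to\operatorname{Aut}^\otimes(\mathrm{id}_{\mathcal B})$. This holds because a tensor automorphism of the identity is a half-braiding on $\mathbf 1$, that is, an object $J\boxtimes J^{-1}$ of $\mathcal B\boxtimes\mathcal B^{\rm rev}$.

### 3.2. The obstruction is Borel

By (E3) we can make the following choices in turn. We make the obvious choices when an argument is $1$.

1. For each $g$, choose an invertible algebra $A_g$ and a tensor isomorphism $e_g:\alpha^+\to\alpha^-\circ\varphi_g$.
2. For each $g,h$, choose an invertible $(A_g\otimes A_h,A_{gh})$-bimodule $N_{g,h}$ that carries the composite of $e_g$ and $e_h$ to $e_{gh}$.
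3. For each $g,h,k$, choose a bimodule isomorphism
$$a_{g,h,k}:(N_{g,h}\otimes A_k)\otimes_{A_{gh}\otimes A_k}N_{gh,k}\to(A_g\otimes N_{h,k})\otimes_{A_g\otimes A_{hk}}N_{g,hk}.$$

The two sides of the pentagon for $a$ are isomorphisms between the same invertible bimodules. They therefore differ by a scalar $o(g,h,k,l)$. This is the obstruction 4-cocycle of [ENO2, DN2]. Rescaling $a$ changes $o$ by the corresponding coboundary.

**Proposition 3.1.** The choices can be made so that $o$ is tame.

*Proof.* Identify $\mathcal B$ with the modules over a finite-dimensional algebra. Encode an object by a module structure on some $\mathbb C^n$, and a morphism by a matrix. The tensor product is given by a fixed bimodule, and the associator and braiding by fixed linear maps. Compute cokernels by row reduction. Then composition, tensor products, relative tensor products and all their structural isomorphisms are tame functions of the codes.

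It follows that algebras, bimodules and bimodule isomorphisms form tame sets. So do the invertible algebras and bimodules: include an inverse and the witnessing isomorphisms in the data, and then project.

Next we encode $e_g$. Let $P$ be the object in the definition of rationality. A natural transformation between right exact functors on $\mathcal B$ is the same as a morphism between their values at $P$ that commutes with $\operatorname{End}P$. Using $\varphi_gP\cong P$, the isomorphism $e_g$ becomes a bimodule isomorphism $e:\alpha^+(P)\to\alpha^-(P)$. Both bimodules have underlying object $P\otimes A_g$. Naturality and monoidality become
$$e\,(f\otimes1)=((g\cdot f)\otimes1)\,e\qquad(f\in\operatorname{End}P),$$
$$(e\otimes_{A_g}e)(f\otimes1)=((g\cdot f)\otimes1)\,e\qquad(f\in\operatorname{Hom}(P,P\otimes P)).$$
The second equation suffices because the maps $P\to P\otimes P$ are jointly surjective. It is enough to let $f$ run through bases, and $g\cdot f$ is a regular function of $g$. So the admissible triples $(g,A_g,e_g)$ form a tame set, which surjects onto $G$. Lemma 2.3 gives a tame choice in step 1.

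The compatibility in step 2 is an equality of natural transformations, so it can be tested at $P$. Because $P$ is equivariant, it is one equation between matrices built from $N_{g,h}$ and the data of step 1. Lemma 2.3 gives a tame choice in step 2, and then in step 3. Finally, $o$ is the ratio of two invertible matrices computed from these data, so it is tame. ∎

### 3.3. Proof of Theorem A(1) and A(3)

By Proposition 3.1 and Lemma 2.1, $o$ is the coboundary of a Borel 3-cochain. Rescale $a$ so that the pentagon holds. Put $\mathcal C_g=\mathcal B_{A_g}$, with product
$$(X,Y)\mapsto(X\otimes Y)\otimes_{A_g\otimes A_h}N_{g,h}.$$
This is the extension associated to our data in [ENO2, DN2]. We recall why it is rigid and crossed braided, since the argument does not use finiteness of the group.

The equivalences (3.1) hold by construction. For $X\in\mathcal C_g$, the functor $-\otimes X:\mathcal B\to\mathcal C_g$ is a module functor between exact module categories. It therefore has left and right adjoints that are exact module functors. By (3.1), these adjoints and their units and counits come from objects and morphisms of $\mathcal C$. This gives both duals of $X$.

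The braiding of $\mathcal B$ makes $\mathcal B$ central in $\mathcal C$, and so identifies left and right module functors. We get equivalences
$$\mathcal C_h\xrightarrow{\ Y\mapsto-\otimes Y\ }\operatorname{Fun}_{\mathcal B}(\mathcal C_g,\mathcal C_{gh})\xleftarrow{\ Y'\mapsto Y'\otimes-\ }\mathcal C_{ghg^{-1}}.$$
They define $\varphi_gY$ together with $c_{X,Y}$, uniquely up to unique isomorphism. The hexagons then define the coherence isomorphisms of $\varphi$, and their axioms follow from this uniqueness. By steps 1 and 2, the action on $\mathcal B$ is the given one. This proves (1). "Borel structure constants" means that $(A,e,N,a)$ are Borel functions.

For (3), take two Borel systems of data that satisfy the pentagon. By (E3), there are Morita equivalences $A_g\sim A'_g$ compatible with $e_g$ and $e'_g$, and then isomorphisms identifying $N_{g,h}$ with $N'_{g,h}$. By Lemma 2.3, these can be chosen as tame functions of the two sets of codes, hence as Borel functions of $g$ and $h$. Under these identifications, $a'/a$ is a Borel 3-cocycle. Lemma 2.1 completes the proof. ∎

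## 4. The ribbon structure and the trace

From now on $G$ is simply connected and $\mathcal B$ is modular. We prove Theorem A(2).

**Lemma 4.1.** In any graded extension of $\mathcal B$, a tensor automorphism of the identity that is trivial on $\mathcal B$ is given by a character of the grading group. For $\mathcal C$ it is therefore trivial.

*Proof.* On each component it is an automorphism of the identity module functor. By (3.1) it is a scalar, and these scalars are multiplicative. Apply Lemma 2.2. ∎

### The pivotal structure

Let $\mathbb D=(-)^{**}$, and let $p$ be the pivotal structure of $\mathcal B$. Through $p$, the functor $\mathbb D|_{\mathcal C_g}$ is a bimodule autoequivalence. By (E1), it is $J_g\otimes-$ for some $J_g\in\operatorname{Inv}Z(\mathcal B)$.

Since $\mathbb D$ is monoidal, $g\mapsto J_g$ is a crossed homomorphism for the action of $G$ on $\operatorname{Inv}Z(\mathcal B)$ defined by the bimodules $\mathcal C_g$. This group is finite. By Lemma 2.2, the action is trivial, and then so is $J$.

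Choose bimodule isomorphisms $p_g:\mathrm{id}\to\mathbb D|_{\mathcal C_g}$ with $p_1=p$. Then $p_g\otimes p_h$ and $p_{gh}$ are isomorphisms between the same two bimodule equivalences $\mathcal C_g\boxtimes_{\mathcal B}\mathcal C_h\to\mathcal C_{gh}$. They differ by a scalar 2-cocycle $\beta(g,h)$, and $p$ extends to $\mathcal C$ exactly when $[\beta]=1$. In the same way, $[\beta]^n$ is the obstruction to extending the $n$-fold composite $p^{(n)}:\mathrm{id}\to\mathbb D^n|_{\mathcal B}$.

The category $\mathcal B$ is unimodular because it is nondegenerate [ENO1]. So $\mathcal C$ is a unimodular tensor category with enough projectives. Radford's formula for such categories [SS] gives a tensor isomorphism $\mathrm{id}\cong\mathbb D^2$. On $\mathcal B$ it differs from $p^{(2)}$ by an element of the finite group $\operatorname{Aut}^\otimes(\mathrm{id}_{\mathcal B})$. Hence some $p^{(2n)}$ extends, and $[\beta]$ is torsion. By Lemma 2.2, $[\beta]=1$.

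Thus $p$ extends, and the extension is unique by Lemma 4.1. The group $G$ permutes the finitely many pivotal structures of $\mathcal B$, so it fixes $p$. By uniqueness it fixes the extension.

### The twist

We adapt the argument of [GP2, §2]. For $X\in\mathcal C_g$, the two positive curls are the natural isomorphisms
$$\theta^r_X=\operatorname{ptr}_R(c_{X,X}),\qquad\theta^l_X=\operatorname{ptr}_L(c_{\varphi_gX,X}).$$
By Reidemeister moves II and III, both satisfy
$$\theta_{X\otimes Y}=c_{\varphi_{gh}Y,\varphi_gX}\,c_{\varphi_gX,\varphi_hY}\,(\theta_X\otimes\theta_Y)\qquad(Y\in\mathcal C_h).$$
So $(\theta^l)^{-1}\theta^r$ is a tensor automorphism of the identity. It is trivial on $\mathcal B$, hence trivial by Lemma 4.1. Thus $\mathcal C$ is ribbon.

### Coloured graphs

We use the calculus of [TV], up to mirror conventions. It does not require semisimplicity.

Let $\Gamma$ be a ribbon graph with a flat $G$-bundle $\rho$ on its complement. Given a trivialization of $\rho$ along the push-off of an edge, a colouring assigns to that edge an object of $\mathcal C_g$, where $g$ is the holonomy of its meridian. Coupons are assigned morphisms in the same way. Changing the trivialization by $k$ changes the colours coherently by $\varphi_k$.

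Each circle component carries a coupon. A link component is thus labelled by $X\in\mathcal C_g$ and a morphism $\varphi_\lambda X\to X$, where $\lambda$ is the holonomy of its longitude. When $\lambda=1$, we may use the identity morphism.

For a graph in $\mathbb R^2\times[0,1]$, with $\rho$ trivialized at a base point in front of the diagram, [TV] defines a morphism $F(\Gamma)$ by the usual diagram rules. It is invariant under isotopy. Changing the trivialization by $k$ replaces it by $\varphi_kF(\Gamma)$.

### The trace

By [GKP], a unimodular pivotal tensor category with enough projectives has a nonzero right trace $\mathsf t$ on its projective objects. It is nondegenerate and unique up to a scalar. So $G$ rescales $\mathsf t$ by a character, and $\mathsf t$ is invariant.

Let $Q\in\mathcal C_h$ be projective and $f\in\operatorname{End}(W\otimes Q)$. Put $c=c_{Q,\varphi_h^{-1}W}$. The graphs representing $\operatorname{ptr}_R(c^{-1}fc)$ and $\operatorname{ptr}_Lf$ are isotopic: pass the $W$-arc behind the coupon. Hence
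$$\mathsf t_{W\otimes Q}(f)=\mathsf t_Q\big(\operatorname{ptr}_R(c^{-1}fc)\big)=\mathsf t_Q(\operatorname{ptr}_Lf).$$
So $\mathsf t$ is two-sided. This proves Theorem A. ∎

## 5. The unrestricted quantum group

We prove Theorem B, using the conventions of [GP2]. The group $G^*$ is the spectrum of the central Hopf subalgebra $Z_0$. This subalgebra is polynomial in the $X_{\pm\beta}^\ell$ and Laurent in the $K_\lambda^\ell$, and $U_\xi(\mathfrak g)$ is free of finite rank over it [DKP]. The category $\mathcal B=\mathcal D_1$ consists of the modules over the small quantum group $u$, in which $K_\lambda^\ell=1$. Our hypotheses on $\ell$ let us choose all the required fractional powers of $\xi$ to be $\ell$-th roots of unity.

Let $\mathcal A$ be the category of finite-dimensional type-one modules over Lusztig's divided power algebra. We use the following facts [Lu, AG, DEN].

- Quantum Frobenius gives $\operatorname{Fr}:\operatorname{Rep}G\to\mathcal A$, which multiplies weights by $\ell$. The divided power $X_{\pm\beta}^{(n)}$ acts on $\operatorname{Fr}W$ by $x_{\pm\beta}^{n/\ell}/(n/\ell)!$ if $\ell\mid n$, and by zero otherwise. Here the $x_{\pm\beta}$ are root vectors of $\mathfrak g$.
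- The category $\mathcal B$ is modular, and restriction identifies it with the de-equivariantization of $\mathcal A$. In particular, for $V,V'\in\mathcal A$, the space $W=\operatorname{Hom}_u(V,V')$ is a $G$-module, and evaluation $\operatorname{Fr}W\otimes V\to V'$ is a morphism of $\mathcal A$.

**Step 1: braiding $\mathcal A$ with $\mathcal D$.** The universal $R$-matrix is
$$R=\mathsf H\prod_\beta\sum_{n\ge0}q_\beta^{n(n-1)/2}(q_\beta-q_\beta^{-1})^n\,\frac{X_\beta^n\otimes X_{-\beta}^n}{[n]_{q_\beta}!}.$$
If one tensor factor has weight $\lambda$, then $\mathsf H$ acts by $K_\lambda$ on the other.

Let $V\in\mathcal A$ and $X\in\mathcal D$. Absorb the factorial into the factor that acts on $V$. The sum is then finite and specializes at $q=\xi$. This gives natural isomorphisms
$$c_{V,X}:V\otimes X\to X\otimes V,\qquad c_{X,V}:X\otimes V\to V\otimes X .$$
They are module maps and satisfy the hexagon identities in both variables. Indeed, weight by weight, these are identities in tensor products of the torsion-free integral forms, so they follow from the identities at generic $q$.

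**Step 2: the elements $\chi_\pm$.** Take $V=\operatorname{Fr}W$ and $X\in\mathcal D_\chi$. Only terms with $\ell\mid n$ survive, and for these $\xi_\beta^{n(n-1)/2}=1$. So $c_{V,X}$ and $c_{X,V}$ are the flip composed with the action on $W$ of $r_+(\chi)$ and $r_-(\chi)$ respectively, where
$$r_\pm(\chi)=s\prod_\beta\exp\!\big((\xi_\beta-\xi_\beta^{-1})^\ell\,\chi(X_{\mp\beta}^\ell)\,x_{\pm\beta}\big)\in B^\pm .$$
Here $s$ is the element of the maximal torus with $\lambda(s)=\chi(K_\lambda^\ell)$.

The hexagons give $r_+(\chi\psi)=r_+(\psi)r_+(\chi)$ and $r_-(\chi\psi)=r_-(\chi)r_-(\psi)$. So $\chi_+=r_+(\chi)^{-1}$ and $\chi_-=r_-(\chi)$ are homomorphisms. The formula shows that $\pi=r_-r_+$ maps onto $B^-B^+$. Also $\pi(\chi\psi)=\pi(\chi)\,\chi_+\pi(\psi)\chi_+^{-1}$, so $\mathcal E$ is a $G^*$-graded extension of $\mathcal B$.

**Step 3: the bimodule category $\mathcal D_\chi$.** Apply naturality and the hexagons to the evaluation $\operatorname{Fr}W\otimes V\to V'$. For $f\in\operatorname{Hom}_u(V,V')$ we obtain
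$$c_{V',X}(f\otimes1)=\big(1\otimes(\chi_+^{-1}\cdot f)\big)c_{V,X},\qquad c_{X,V'}(1\otimes f)=\big((\chi_-\cdot f)\otimes1\big)c_{X,V}.$$
Every object of $\mathcal B$ is the cokernel of such an $f$. So these maps extend uniquely to natural isomorphisms
$$V\otimes X\cong X\otimes\varphi_{\chi_+}^{-1}V,\qquad X\otimes V\cong\varphi_{\chi_-}V\otimes X\qquad(V\in\mathcal B).$$
By the hexagons, they are monoidal in $V$ and are isomorphisms of left module endofunctors of $\mathcal D_\chi$:
$$\alpha^+(V)\ \cong\ -\otimes\varphi_{\chi_+}^{-1}V\ \cong\ \alpha^-(\varphi_{\pi(\chi)}V).\tag{5.1}$$

The first isomorphism says that the right action on $\mathcal D_\chi$ is the one induced from the left action by the braiding, precomposed with $\varphi_{\chi_+}$. The bimodule $\mathcal D_\chi$ is invertible by (E1), so the left module $\mathcal D_\chi$ lies in $\operatorname{Pic}(\mathcal B)$. By (5.1), its image under $\partial$ is $\varphi_{\pi(\chi)}$. By (E3), $\mathcal D_\chi\simeq\mathcal C_{\pi(\chi)}$ as left modules. Hence $\mathcal D_\chi\simeq\mathcal E_\chi$ as bimodules.

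**Step 4: the tensor equivalence.** On a one-dimensional $u$-module, the $X_{\pm\beta}$ vanish and $K_\alpha^2=1$ for every root $\alpha$. The hypotheses on $\ell$ then force the module to be trivial. So $\operatorname{Inv}\mathcal B=1$ and $\operatorname{Inv}Z(\mathcal B)=1$. By (E2), $\mathcal D^\omega\simeq\mathcal E$ for some 3-cocycle $\omega$.

Regard $\mathcal D^\omega$ as the diagonal subcategory of $\mathcal D\boxtimes\mathrm{Vec}_{G^*}^\omega$, where the simple objects of the second factor have dimension $1$. It inherits the pivotal structure and the two-sided trace $\mathsf t'$ of [GP2, §4.5].

The pivotal structure of $\mathcal B$ is unique, since $\operatorname{Aut}^\otimes(\mathrm{id}_{\mathcal B})=1$. By Lemma 4.1, the two pivotal structures on $\mathcal E$ differ by a character $\nu$ of $G^*$. Changing a pivotal structure by $\nu$ multiplies right and left traces by mutually inverse factors. Normalize $\mathsf t'=\mathsf t$ on $\mathcal B$. Uniqueness of one-sided traces then gives $\mathsf t'=\nu\mathsf t=\nu^{-1}\mathsf t$, so $\nu^2=1$. Since $G^*$ is generated by divisible subgroups, $\nu=1$.

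**Step 5: all components.** Every $g\in G$ is conjugate into $B^-\subset\pi(G^*)$, and $\varphi$ identifies conjugate components. If $g$ is regular semisimple, it is conjugate to $s^2=\pi(\chi)$, where $\chi(X_{\pm\beta}^\ell)=0$ and $\chi(K_\beta^\ell)\ne\pm1$ for all roots $\beta$. For such $\chi$, the category $\mathcal D_\chi$ is semisimple [GP2, §4.3]. ∎

## 6. Invariants of links and 3-manifolds

### 6.1. Graphs in $S^3$

Let $\Gamma\subset S^3$ be a coloured graph with a projective edge. Remove a small ball around a point of that edge to obtain a $(1,1)$-graph $\Gamma'$, and put
$$F'(\Gamma)=\mathsf t\big(F(\Gamma')\big).$$
This is independent of the trivialization because $\mathsf t$ is $G$-invariant.

It is also independent of the point. Given two points, remove a ball that contains both on parallel strands. What remains evaluates to some $f\in\operatorname{End}(X\otimes Y)$. The two values are $\mathsf t_X(\operatorname{ptr}_Rf)$ and $\mathsf t_Y(\operatorname{ptr}_Lf)$, and both equal $\mathsf t_{X\otimes Y}(f)$. So $F'$ is an invariant of coloured graphs with arbitrary flat connections.

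### 6.2. Integrals in every degree

Let $\mathbb L_g=\int^{X\in\mathcal C_g}X^*\otimes X\in\mathcal B$, with structure maps $i_X$. The integrand is exact in each variable. So for a projective generator $X$, the coend is the quotient of $X^*\otimes X$ by the images of $f^*\otimes1-1\otimes f$, for $f\in\operatorname{End}X$. The same description gives, for projective $R\in\mathcal B$,
$$\operatorname{Hom}(R,\mathbb L_g)=\int^{X\in\mathcal C_g}\operatorname{Hom}(R,X^*\otimes X).\tag{6.1}$$
For $Y\in\mathcal C_h$, define $m_Y:Y^*\otimes\mathbb L_g\otimes Y\to\mathbb L_{gh}$ by $m_Y(1\otimes i_X\otimes1)=i_{X\otimes Y}$. Then $m_{X\otimes Y}=m_Y(1\otimes m_X\otimes1)$.

We use Lyubashenko's integral [KL; DGGPR, §2]. It is a nonzero morphism $\Lambda:\mathbf 1\to\mathbb L_1$, unique up to a scalar, such that $m_V(1\otimes\Lambda\otimes1)=\Lambda\operatorname{ev}_V$ for all $V\in\mathcal B$. Its values $\Delta_\pm$ on the $\pm1$-framed unknots are nonzero. Scale it so that $\Delta_+\Delta_-=1$.

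**Lemma 6.1.** There is a unique family $\Lambda_g:\mathbf 1\to\mathbb L_g$ with $\Lambda_1=\Lambda$ and
$$m_Y(1\otimes\Lambda_g\otimes1)=\Lambda_{gh}\operatorname{ev}_Y\qquad(Y\in\mathcal C_h).\tag{6.2}$$
The family is $G$-invariant, and each $\Lambda_g$ is nonzero.

*Proof.* For $Y\in\mathcal C_h$, let $\eta_Y:Y\to Y\otimes\mathbb L_h$ be the mate of $m_Y(1\otimes\Lambda\otimes1)$. It is natural in $Y$. The integral property gives $\eta_{V\otimes Y}=1_V\otimes\eta_Y$ for $V\in\mathcal B$. By (3.1), $\eta_Y=1_Y\otimes\Lambda_h$ for a unique $\Lambda_h$. This is (6.2) for $g=1$.

For general $g$, take a nonzero $X\in\mathcal C_g$. Then
$$m_Y(1\otimes\Lambda_g\operatorname{ev}_X\otimes1)=m_{X\otimes Y}(1\otimes\Lambda\otimes1)=\Lambda_{gh}\operatorname{ev}_Y(1\otimes\operatorname{ev}_X\otimes1).$$
Cancelling the epimorphism $1\otimes\operatorname{ev}_X\otimes1$ gives (6.2). The case $h=g^{-1}$ shows that $\Lambda_g\neq0$.

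Finally, $G$ rescales $\Lambda$ by a character, so it fixes $\Lambda$. By uniqueness it fixes the family. ∎

### 6.3. Red components

Consider a coloured graph in $S^3$ with a projective edge, together with some uncoloured oriented framed knots, called *red*. We require the flat bundle on the complement to have trivial holonomy along each red longitude. We evaluate red components by a variant of the red-to-blue operation of [DGGPR, §4].

Let $K$ be red, with meridian holonomy $g$. A *tether* for $K$ consists of:

- a projective $R\in\mathcal B$ and an epimorphism $\varepsilon:R\to\mathbf 1$;
- a colour $X\in\mathcal C_g$ for $K$, and a coupon $\kappa:R\to X^*\otimes X$ replacing a small cup of $K$, with $i_X\kappa=\Lambda_g\varepsilon$;
- a coupon $j:Q\to R\otimes Q$ on a projective edge of the graph, with $(\varepsilon\otimes1)j=1_Q$;
- any ribbon coloured $R$ joining $j$ to $\kappa$.

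Tethers exist because $R$ and $Q$ are projective. The new ribbon has degree $1$, so the flat bundle is simply restricted to the new complement. The conditions do not depend on trivializations, by Lemma 6.1. Define $\langle\,\cdot\,\rangle$ by tethering every red component and applying $F'$.

We use the following observation twice.

> **(∗)** Suppose a knot with trivial longitudinal holonomy passes through a single coupon $\kappa:R\to X^*\otimes X$, where $R\in\mathcal B$ is projective. Then $F'$ depends on $(X,\kappa)$ only through $i_X\kappa$.

Indeed, $F'$ is linear in $\kappa$. It is dinatural in $X$, because a morphism can be slid around the knot and returns unchanged. So (∗) follows from (6.1).

**Lemma 6.2.** The bracket has the following properties.

1. It is independent of the tethers.
2. It is unchanged when an edge or a red component slides over a red component.
3. Adding a split $\pm1$-framed red unknot multiplies it by $\Delta_\pm$.
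4. It is independent of the orientations of the red components.

*Proof.* (1) Take two tethers for $K$, keeping all others fixed. After an isotopy, they reach $K$ at the same place and are otherwise disjoint. Form the graph that contains both ribbons and a single coupon on $K$ with source $R\otimes R'$.

If this coupon is $\kappa\otimes\varepsilon'$, the second ribbon retracts and cancels against $j'$, leaving the first tether. If it is $\varepsilon\otimes\kappa'$, we are left with the second tether. Both coupons have image $\Lambda_g(\varepsilon\otimes\varepsilon')$ in $\operatorname{Hom}(R\otimes R',\mathbb L_g)$. So (∗) applies.

(2) By tethering the moving component first, we may assume that an edge coloured $Y\in\mathcal C_h$ slides over $K$. Replace $Y$ by $Y^*$ if the orientations require it. Pull the edge along the sliding band to a tubular neighbourhood of $K$, where it arrives as two strands $Y^*$ and $Y$.

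Before the slide, these strands are joined by $\operatorname{ev}_Y$. After the slide, they continue parallel to $K$. The bundle outside the neighbourhood and the band is unchanged. So if $K$ has degree $g$ after the slide, it has degree $gh$ before.

Choose a tether $(R,\varepsilon,X,\kappa)$ after the slide and a tether $(R',\varepsilon',X',\kappa')$ before it. Include both ribbons, as in (1). Each picture then consists of the core of the neighbourhood with one coupon, whose source is the projective object $R'\otimes Y^*\otimes R\otimes Y$ of $\mathcal B$.

- After the slide, the colour is $X\otimes Y$ and the coupon is $\varepsilon'\otimes1\otimes\kappa\otimes1$.
- Before the slide, the colour is $X'$ and the coupon is $\kappa'\otimes\operatorname{ev}_Y(1\otimes\varepsilon\otimes1)$.

By (6.2), both coupons have image $\Lambda_{gh}\big(\varepsilon'\otimes\operatorname{ev}_Y(1\otimes\varepsilon\otimes1)\big)$. So (∗) applies.

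(3) The longitude of such an unknot is homotopic to its meridian or its inverse, so the unknot has degree $1$. Together with its coupon it evaluates to $\Delta_\pm\varepsilon$. The tether then retracts.

(4) Let $K$ have framing $n$, and add a split $+1$-framed red unknot $O$. Perform three slides near $K$.

- Slide $O$ over $K$. It becomes a parallel $K'$ with framing $n+1$.
- Slide $K$ over $K'$. It becomes a $+1$-framed meridian of $K'$.
- Slide $K'$ over this meridian to unlink the two. Now $K'$ has framing $n$.

The result is the original link with the roles of $K$ and $O$ exchanged. The orientation of $K'$ comes from that of $O$, which was arbitrary. Now apply (2) and (3). ∎

**Lemma 6.3.** Put $\mathsf d(X)=\mathsf t_X(1_X)$. The trace can be scaled so that, whenever $\mathcal C_g$ is semisimple, a red component of degree $g$ has the same bracket as that component coloured by
$$\Omega_g=\sum_{X\in\operatorname{Irr}\mathcal C_g}\mathsf d(X)\,X .$$

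*Proof.* In this case $\mathbb L_g=\bigoplus_XX^*\otimes X$. So $\Lambda_g=\sum_Xw_X\,i_X\widetilde{\operatorname{coev}}_X$ for some scalars $w_X$. We may take $\kappa$ to factor through $\varepsilon$. The tether then retracts, leaving the colour $\sum w_XX$.

Let $X\in\mathcal C_g$ and $S\in\mathcal C_{gh}$ be simple, with both components semisimple. Take $Y=X^*\otimes S$, so that $S$ occurs in $X\otimes Y$ with multiplicity $N>0$. For each simple $X'\in\mathcal C_g$, choose dual bases $v_a:X'\otimes Y\to S$ and $v^a:S\to X'\otimes Y$. Rotating the $S$-component of (6.2) gives
$$\sum_{X'}w_{X'}\sum_a\hat v_a\hat v^a=w_S\,1_{S\otimes Y^*},$$
where $\hat v_a:X'\to S\otimes Y^*$ and $\hat v^a:S\otimes Y^*\to X'$ are the mates.

The partial trace property gives $\mathsf t(\hat v_a\hat v^a)=\mathsf t(v^av_a)=\mathsf d(S)$. Taking the trace on the $X$-isotypic part yields $Nw_X\mathsf d(S)=Nw_S\mathsf d(X)$. Nondegeneracy gives $\mathsf d(X)\ne0$. So $w_X/\mathsf d(X)$ is independent of $X$ and $g$. It is nonzero by Lemma 6.1. ∎

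Fix this scaling. If the graph has no projective edge but some red component has semisimple degree, colour that component by $\Omega_g$ and use it as the projective edge. By Lemma 6.3, the bracket does not depend on which such component is used.

### 6.4. Proof of Theorem C

Present $(M,\Gamma)$ by surgery on a framed link $L\subset S^3$, and regard $L$ as red. Its longitudes bound discs in $M\setminus\Gamma$, so they have trivial holonomy. Call the presentation *computable* if the bracket is defined. In that case put
$$Z(M,\Gamma,\rho)=\Delta_+^{-\sigma(L)}\,\langle L\cup\Gamma\rangle,\tag{6.3}$$
where $\sigma(L)$ is the signature of the linking matrix.

We use Kirby's theorem in its form for graphs [RT, Tu]. Any orientation-preserving diffeomorphism between two presented pairs is realized by isotopies, by adding or removing split $\pm1$-framed unknots, and by slides of edges or surgery components over surgery components. The flat bundle is carried along by these moves. If $\Gamma$ has a projective edge, invariance follows from Lemma 6.2.

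Otherwise, choose a framed knot $\gamma\subset M\setminus\Gamma$ whose holonomy $g$ has $\mathcal C_g$ semisimple. Let $\mu$ be a small $0$-framed meridian of $\gamma$. Surgery on $\gamma\cup\mu$ returns the same solid torus neighbourhood of $\gamma$. So for any presentation $L$, the link $L\cup\gamma\cup\mu$ presents the same triple, and it has the same signature.

The surgery relation along $\mu$ kills the meridian of $\gamma$. The relation along $\gamma$ then shows that the meridian of $\mu$ has holonomy conjugate to $g^{\pm1}$. So the new presentation is computable. In particular, computable presentations exist.

Suppose that $L$ is already computable, and let $K\subset L$ have semisimple degree. Colour $K$ by $\Omega$, and treat it as part of the graph in the manifold presented by $L\setminus K$. The case already proved gives
$$\langle L\cup\Gamma\rangle=\langle L\cup\gamma\cup\mu\cup\Gamma\rangle .$$

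Now let $L'$ be another computable presentation. Relate $L$ to $L'$ by Kirby moves for the graph $\Gamma\cup\gamma\cup\mu$. Keep $\mu$ coloured by $\Omega$, so that a projective edge is present throughout. By Lemma 6.2, the presentations $L\cup\gamma\cup\mu$ and $L'\cup\gamma\cup\mu$ give the same value of (6.3). Hence so do $L$ and $L'$.

Finally, let $\rho$ be trivial and route all tethers to the bottom of the diagram. Since $i_X\kappa=\Lambda\varepsilon$, the bracket evaluates each surgery component on $\Lambda$. So (6.3) is the formula of [DGGPR], with the normalization $\Delta_+\Delta_-=1$. ∎
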